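\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\grow}{\P_p(\text{\rm indefinite growth})}
\newcommand{\dof}{\bf}
\newcounter{mycount}
\newenvironment{mylist}{\begin{list}{{\rm (\roman{mycount})}}%
{\usecounter{mycount}\itemsep 0pt}}{\end{list}}

\title{Local Bootstrap Percolation\\ in All Dimensions and to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\renewcommand{\thefootnote}{}
\footnotetext{{\bf Key words:} bootstrap percolation, metastability,
asymptotic expansion, matching polynomial}
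\footnotetext{{\bf Mathematics Subject Classifications:} Primary 60K35;
Secondary 41A60, 82B43}

\begin{abstract}
In local bootstrap percolation on $\Z^d$, one active cluster spreads from
the origin by absorbing occupied sites, which have density $p$. For every
$d\ge2$ we prove that the probability that it takes over the lattice is
asymptotic, as $p\to0$, to a constant times
$$p^{\nu}(\log p^{-1})^{\nu'}\exp\big[-\lambda_1p^{-1/(d-1)}
+\lambda_2p^{-1/(2d-2)}-\lambda_3p^{-1/(4d-4)}\big],$$
where the $\lambda_i$ are explicit integrals. We also show that the
relative error has a complete asymptotic expansion, on the scale $p^{1/4}$
if $d=2$ and on the scale $1/\log p^{-1}$ if $d\ge3$.
\end{abstract}

\section{Introduction}

Fix $d\ge2$. In {\dof local bootstrap percolation}, a site of $\Z^d$ may be
{\dof empty}, {\dof occupied} or {\dof active}. At time $0$ the sites are
independently empty with probability $1-p$. A site that is not empty is
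active if it is the origin, and occupied otherwise. At each later step, the
only changes are these.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(L1)] An occupied site turns active if its $\ell^1$-distance from the
active set is at most $2$.
\item[(L2)] An empty site turns active if two or more of its nearest
neighbors are active.
\end{itemize}
{\dof Indefinite growth} means that each site is active at some time. For
$d=2$, Gravner and Holroyd \cite{gh-local} proved that
\begin{equation}\label{GH}
c\,p^{-1/2}\le\log\grow+\frac{\pi^2}{9p}\le C\,p^{-1/2}(\log p^{-1})^3
\end{equation}
for small $p$. We find the asymptotics of the probability itself, in every
dimension. Put
$$\Lambda(p)=-\frac{\lambda_1}{p^{1/(d-1)}}+\frac{\lambda_2}{p^{1/(2d-2)}}
-\frac{\lambda_3}{p^{1/(4d-4)}},$$
with the positive constants $\lambda_i=\lambda_i(d)$ given in
\eqref{lambdas} below.

\begin{thm}[growth probability]\label{main}
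For every $d\ge2$ there are constants $c>0$ and $\nu,\nu'$ such that, as
$p\to0$,
$$\grow\sim c\,p^{\nu}(\log p^{-1})^{\nu'}e^{\Lambda(p)}.$$
\end{thm}

The error can be expanded to all orders. Let $q=-\log(1-p)$, and define
$z_*\sim(2d-2)^{-1}\log p^{-1}$ by $z_*^{d-2}e^{(2d-2)z_*}=1/q$.

\begin{thm}[complete expansion]\label{full}
There are constants $c_k,c_k'$, depending only on $d$, such that the
following holds for every $n$ as $p\to0$.
\begin{mylist}
\item If $d=2$, then $c'_k=0$ for odd $k$, and
$$\log\grow=\Lambda(p)+\sum_{k=0}^n(c_k+c'_k\log p)\,p^{k/4}+o(p^{n/4}).$$
\item If $d\ge3$, then
$$\log\grow=\Lambda(p)+\nu\log p+\nu'\log z_*
+\sum_{k=0}^n\frac{c_k}{z_*^{k}}+o(z_*^{-n}).$$
\end{mylist}
\end{thm}

\paragraph{The constants.}
Let $z\in(0,\infty)$ and $r\in(0,1)$ be related by
$$e^{-z}=\frac{1-r}{Q},\qquad Q=1-r+r^2.$$
Then $g(z)=\log(Q/r)$ is the function $g$ of Holroyd \cite{h-boot}. Define
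the polynomial
$$\cM(x_1,\dots,x_d)=\exp\Big(-\sum_{i<j}\partial_i\partial_j\Big)
\,x_1^2\cdots x_d^2.$$
Write $\one=(1,\dots,1)$. Let $\mu$ be the largest root of $\cM(x\one)$,
and let $\delta$ be the value of
$(\partial_1\partial_2\cM-\partial_1^2\cM)/(d\,\partial_1\cM)$ at
$\mu\one$. Then
\begin{equation}\label{lambdas}
\begin{gathered}
\lambda_1=d\int_0^\infty g(x^{d-1})\,dx,\qquad
\lambda_2=\frac{d\mu}{d-1}\int_0^1z^{-\frac{d-2}{2d-2}}\,
\frac{\sqrt{3-r}}{Q}\,dr,\\
\lambda_3=\frac{d\sqrt\delta}{2}\int_0^1z^{-\frac{d-2}{4d-4}}
\sqrt{\frac{3+Q}{r(1-r)Q}}\;\frac{dr}{(3-r)^{1/4}}.
\end{gathered}
\end{equation}
For $d=2$ we have $\mu=\sqrt{2+\sqrt2}$ and $\delta=1/(2\mu)$, and
$$\lambda_1=\pi^2/9,\qquad\lambda_2\approx7.0545,\qquad
\lambda_3\approx2.752,\qquad\nu'=0.$$
The exponents $\nu,\nu'$ are determined by a finite algebraic computation;
see \eqref{nu}. We have no formula for the constant $c$.

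\paragraph{Earlier work.}
The leading term in \eqref{GH} comes from \cite{h-boot}, and the lower bound
from \cite{gh-slow}. Bringmann and Mahlburg \cite{bm} reduced the power of
the logarithm to $5/2$. For standard (non-local) bootstrap percolation on
$\Z^2$, the analogue of the upper bound was proved in \cite{ghm}, and
Hartarsky and Morris \cite{hm} removed the logarithm.

The closest work is that of Hartarsky and Teixeira \cite{ht}. Through the
local model, they found the coefficient of $p^{-1/2}$ for the Frob\"ose
variant, with error $O(p^{-1/3}\log^2p^{-1})$. They also state such a result
for the two-neighbor rule, proving one of the two bounds in detail. Their
constant is also $7.0545$, but it is attached to the infection time, which
should scale as the inverse square root of the growth probability. The
normalizations thus appear to differ by a factor $2$; we make no use of that
result. The modified variant is treated in \cite{hmt}.

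For $d\ge3$, the leading term for the standard model was found in
\cite{bbdm}, and a one-sided bound on the second term in \cite{uzzell}. We
know of no published result that determines a third term for the
two-neighbor rule in any dimension.

\paragraph{Comparison with numerical results.}
Local models lend themselves to exact computation \cite{dlbd,ht-num}. For the
planar Frob\"ose variant, the data of \cite{ht-num} suggested a third term of
order about $p^{-1/5}$. For the planar model considered here, the third term
has order $p^{-1/4}$.

\paragraph{Outline of proof.}
In Section \ref{sec:rec}, inclusion--exclusion gives a single linear
recursion for the probability of growth from a box. It replaces the
many-state Markov chains of \cite{dlbd,ht}. Its coefficients have both signs,
but its Green function is non-negative.

In Section \ref{sec:wkb} we solve the recursion approximately by the WKB
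method. The order in which the faces advance is described by the matching
polynomial $\cM$, which yields $\lambda_2$. The differences between the side
lengths behave as a harmonic oscillator, whose ground state energy yields
$\lambda_3$.

In Section \ref{sec:bounds} we build a supersolution. This uses a
differential form of the variational principle of \cite{h-boot}, and is
similar in spirit to the treatment of recurrences in \cite{efw}. Sections
\ref{sec:poly} and \ref{sec:ratio} show that the true and approximate
solutions are nearly proportional.

The WKB method fails for boxes of bounded size, and again for boxes that are
likely to grow for ever. Each of these ranges contributes an unknown factor.
In Section \ref{sec:end} we expand both factors, by approximating them with
polynomials and applying Markov's inequality for derivatives. A related use
of that inequality appears in \cite{cgtv}.

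\section{Recursion}\label{sec:rec}

We always assume that $p$ is small. The positive constants $c,C$ do not
depend on $p$ and may change from line to line. They may depend on the
integers $J$ and $M$ introduced later, except when they appear as exponents.
We write $\asymp$ for equality up to such constants.

A {\dof box} $R$ is a product of $d$ finite integer intervals, and $\dim R$
is its vector of side lengths. Its {\dof halo} $\partial R$ is the set of
sites at $\ell^1$-distance $1$ or $2$ from it. Start with $R$ active and the
other sites independently occupied with probability $p$. Let $u(a)$ be the
probability of indefinite growth when $\dim R=a$, so that
$$\grow=p\,u(\one).$$

If $S\subseteq\partial R$ is occupied, then the smallest box $R\vee S$
containing $R\cup S$ becomes active. If $\partial R$ is empty, nothing
changes. Hence the final active set is an increasing union of boxes. Almost
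surely every axis-parallel half-line contains an occupied site, and then the
final set is a box or $\Z^d$. Define
$$Lw(a)=\sum_{S\subseteq\partial R}(-p)^{|S|}\,w\big(\dim(R\vee S)\big)
=\sum_{j\in\{0,\dots,4\}^d}L_j(a)\,w(a+j),$$
and note that $L_0=1$. We say that $R$ {\dof fills} $R'\supseteq R$ if $R'$
becomes active when all sites outside it are made empty. Let $\Gamma(a,b)$ be
the expected number of boxes with dimensions $b$ that $R$ fills. It vanishes
unless $b\ge a$.

\begin{lemma}[recursion]\label{rec}
We have $Lu=0$ and $1-u=\Gamma L1$. If $w$ has finite support, then
$L\Gamma w=\Gamma Lw=w$. For $b\ge a$,
\begin{equation}\label{green}
\Gamma(a,b)\le\prod_i(b_i-a_i+1),\qquad
\Gamma(a,b)\,u(b)\le u(a)\prod_i(b_i-a_i+1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be a bounded translation-invariant function of the final set,
with expectation $\Phi(a)$. If $S\subseteq\partial R$ is occupied, the final
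set is the one obtained from $R\vee S$, which depends only on sites outside
$R\vee S$. Expanding the indicator that $\partial R$ is empty by
inclusion--exclusion, we get $L\Phi(a)=\varphi(R)(1-p)^{|\partial R|}$.
Taking the indicator of $\Z^d$ gives $Lu=0$.

The final set is $R'$ exactly when $R$ fills $R'$ and $\partial R'$ is empty.
So it has dimensions $b$ with probability $\Gamma(a,b)\,L1(b)$. This gives
$1-u=\Gamma L1$ and $L\Gamma w=w$. Now $\Gamma Lw-w$ has finite support and
is annihilated by $L$, so it vanishes.

Finally, the product in \eqref{green} counts the boxes $R'$, and the event
that $R$ fills $R'$ is independent of the sites outside $R'$.
\end{proof}

We next make $L$ explicit. The {\dof level} of $a$ is
$m=(a_1\cdots a_d)^{1/d}$. Put
$$z=qm^{d-1},\qquad z_i=\frac{zm}{a_i},\qquad T_i=e^{-z_i},\qquad
p_{ij}=1-\exp\Big(-\frac{zm}{a_ia_j}\Big).$$
The halo has two layers of $m^d/a_i$ sites beside each face perpendicular to
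axis $i$. It also has a {\dof ridge} of $m^d/(a_ia_j)$ sites between any two
non-opposite faces. A face advances by $2$ if $S$ meets its outer layer.
Failing that, it advances by $1$ if $S$ meets its inner layer or an adjoining
ridge. Let $X_i$ be the unit shift in coordinate $i$. Grouping the sets $S$
by the set $E$ of ridges that they meet, we obtain
\begin{equation}\label{L}
L=\sum_E\ \prod_{\text{ridges in }E}(-p_{ij})
\prod_{\text{faces adjoining }E}G_i\prod_{\text{other faces}}F_i,
\end{equation}
where
\begin{equation}\label{FG}
G_i=T_iX_i(1-X_i)+T_i^2X_i^2,\qquad F_i=1-X_i+G_i.
\end{equation}
All coefficients here are evaluated at $a$; the shifts do not act on them.

Write $r=r(z)$ and $r_i=r(z_i)$. We may equally compute $Lw(a)$ by applying
\eqref{L} at $j=0$ to the function
\begin{equation}\label{K}
\cK(j)=w(a+j)\exp\Big(-\sum_ij_i\,g(z_i(a))\Big),
\end{equation}
provided that we replace \eqref{FG} by
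\begin{equation}\label{FG2}
G_i=\frac{1-r_i}{r_i}X_i(1-r_iX_i),\qquad
F_i=(1-X_i)\big(1+(1-r_i)X_i\big).
\end{equation}
Differentiation gives
\begin{equation}\label{derivs}
\frac{dr}{dz}=\frac{(1-r)Q}{r(2-r)},\qquad
g'(z)=-\kappa\,\frac{(1-r)^2}{r^2},\qquad
g''(z)=\eta\,\frac{(1-r)^2}{r^4},
\end{equation}
where $\kappa=(1+r)/(2-r)$ and $\eta=Q(3+Q)/(2-r)^3$. Also, $r/\sqrt z$ is an
analytic function of $\sqrt z$ near $0$, and $(1-r)e^z$ is an analytic
function of $e^{-z}$ near $0$. Both take the value $1$ there.

\section{Approximate Solution}\label{sec:wkb}

We now allow $a$ to be real, and attach to each level the scales
$$h=\frac zm,\qquad\ell=\frac{r^2}h,\qquad\tau=\frac\ell m,\qquad
\gamma=\sqrt h\,\frac{1-r}r,\qquad\e=(\gamma\ell)^{-1/4}.$$
They satisfy $\tau\le1$ and
$$\gamma=(1-r)^2\e^4,\quad\sqrt h=r(1-r)\e^4,\quad
\tau\asymp\frac1{1+z},\quad\e^8\asymp\frac{(1+z)e^{2z}}m.$$
Let $m_*$ be the level where $z=z_*$, or equivalently $ze^{2z}=m$. For
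$m\le m_*$ we have $ze^{2z}\le m$, and $\e$ is small when $m$ and $z_*-z$ are
both large. On an interval of levels, $\e$ is at most $C$ times the larger of
its values at the ends. Moreover,
\begin{equation}\label{integrable}
\int_1^{m_*}\gamma\e^6\,dm\le C.
\end{equation}
We describe the shape of a box by the vectors $\xi$ and $\zeta=\e\xi$, where
$$a_i=m\exp(\tau\e^3\xi_i),\qquad\textstyle\sum_i\xi_i=0.$$
Where $\e$ is small and $\zeta$ is bounded, a bounded change in $a$ changes
$\zeta$ by $o(1)$.

\begin{lemma}[matchings]\label{match}
The polynomial $\cM(\mu\one+y)$ has no constant term, and its coefficient of
$y^\alpha$ is positive for every non-zero $\alpha\in\{0,1,2\}^d$. If
$\operatorname{Re}y_i\ge0$ for all $i$, then
$$|\cM(\mu\one+y)|\ge c\,\min\Big\{1,\,\Big|\sum_iy_i\Big|+|y|^2\Big\}
\prod_i(1+|y_i|)^2.$$
Also, $\delta>0$.
\end{lemma}

\begin{proof}
Consider the connected graph whose vertices are the faces and whose edges are
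the ridges. For an induced subgraph $H$, let $\cM_H$ be the sum over its
matchings $E$ of $(-1)^{|E|}\prod x_v$, the product being over unmatched
vertices. The whole graph gives $\cM$ when opposite faces share a variable.

On the diagonal, the roots of a matching polynomial are real. Deleting a
vertex does not increase the largest root, and strictly decreases it if the
graph is connected; see \cite{hl} and \cite[Chapter 6]{godsil}. So
$\cM_H(\mu\one)>0$ for every proper $H$. Since $\partial_v\cM_H=\cM_{H-v}$,
the first assertion follows, and $\cM_H(x)>0$ for proper $H$ when all
$x_v\ge\mu$.

We now use a standard induction (compare \cite{ss}). From
$$\frac{\cM_H}{\cM_{H-v}}=x_v-\sum_{v'\sim v}\frac{\cM_{H-v-v'}}{\cM_{H-v}}$$
we see that, if all $|x_v|\ge\mu$, the modulus of this ratio is at least its
value at $(|x_v|)_v$. Hence $|\cM(x)|\ge\cM(|x_1|,\dots,|x_d|)$. As
$|\mu+y_i|^2\ge\mu^2+|y_i|^2$, this proves the inequality without the term
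$|\sum y_i|$. That term may be added because
$\cM(\mu\one+y)=\partial_1\cM(\mu\one)\sum y_i+O(|y|^2)$.

Finally, if $k$ is real and $\sum k_i=0$, then
$$\cM(\mu\one+t\one+\mathrm ik)
=d\,\partial_1\cM(\mu\one)\,(t+\delta|k|^2/2)+o(|t|+|k|^2).$$
If $\delta\le0$, the choice $t=-\delta|k|^2/2$ contradicts the inequality.
\end{proof}

Put
$$\theta=\kappa+\frac{(1-r)^2}{(2-r)^2}=\frac{3-r}{(2-r)^2},\qquad
\sigma(x)=\theta^d\cM(x/\sqrt\theta),\qquad\omega_0=\mu\sqrt\theta,$$
and $\sigma'=\partial_1\sigma(\omega_0\one)>0$. Fix $J\ge4$ and let
$\Omega=\sum_{j=0}^J\omega_j(r,\tau)\e^{2j}$, where $\omega_1,\omega_2,\dots$
are analytic functions on $[0,1]^2$, to be chosen shortly. Define $f$ by
\begin{equation}\label{f}
\log f(a)=\sum_i\int_m^{a_i}g(zm/t)\,dt
-d\int_m^{m_*}\big(g(z)-\gamma\Omega\big)\,dm,
\end{equation}
where the last integrand is a function of the running level. Since
$\sum_j\log(a_j/m)=0$, differentiation gives
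\begin{equation}\label{gradient}
\begin{gathered}
\partial_i\log f=g(z_i)-\frac m{a_i}\big(zB+\gamma\Omega\big),\\
B=\sum_j\int_m^{a_j}\big(|g'(zm/t)|-|g'(z)|\big)\frac{dt}t.
\end{gathered}
\end{equation}
Each term of $B$ is non-negative, because $g$ is convex. We shall work with
$$\cL w=\frac{L(fw)}{(2-r)^{2d}\gamma^{2d}f}\qquad\text{and}\qquad
D_i=\frac{X_i-1}\gamma,$$
where $\gamma$ is frozen at the base point $a$. Call a quantity
{\dof regular} if it is an analytic function of $(r,\tau,\e^2,\zeta)$ for
$r,\tau\in[0,1]$, bounded $\zeta$ and small $\e$. Here $r$ and $\tau$ are
treated as independent variables.

\begin{lemma}[local form]\label{local}
For bounded $\zeta$ and small $\e$,
$$\cL w(a)=\sum_{\alpha,j\in\{0,1,2\}^d}A_{\alpha j}\,D^\alpha w(a+j),$$
where the $A_{\alpha j}$ are regular, and are $O(1-r)$ if $j\ne0$. With
$x=\Omega+\frac12\eta|\zeta|^2$, we have coefficientwise
$$\sum_{\alpha,j}A_{\alpha j}\,y^\alpha
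=\sigma(x\one-y)+O(\e^2|\zeta|+\e^4).$$
\end{lemma}

\begin{proof}
In this proof, $\approx$ denotes equality up to a regular term that is
$O(\e^2|\zeta|+\e^4)$. Regular quantities may also depend analytically on a
bounded vector $\iota$.

At the point $a+\iota/\gamma$, whose coordinates are
$m(e^{\tau\e^2\zeta_i}+\tau\e^4\iota_i)$, each of $z,z_1,\dots,z_d$ has the
form $z+r^2t$ with $t\approx0$. By \eqref{derivs}, the ratio
$v=r(z+r^2t)/r$ solves
$$\frac{dv}{dt}=\frac{(1-rv)\,Q(rv)}{v(2-rv)},\qquad v(0)=1.$$
So $v$ and $(1-rv)/(1-r)$ are analytic in $(r,t)$ for all $r\in[0,1]$, and
equal $1$ at $t=0$. Substituting this and \eqref{derivs} into
\eqref{gradient}, we find that
$$\psi(\iota):=\log\frac{f(a+\iota/\gamma)}{f(a)}
-\sum_i\frac{\iota_i\,g(z_i(a))}\gamma
\approx-x\sum_i\iota_i-\kappa\sum_{i<j}\iota_i\iota_j.$$

In \eqref{FG2} we have
$$\frac{F_i}\gamma=-D_i\big(1+(1-r_i)X_i\big),\qquad
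\frac{\sqrt h\,G_i}\gamma=\frac{r(1-r_i)}{r_i(1-r)}\,
X_i\big(1-r_i-r_i\gamma D_i\big),$$
and $p_{ij}/h\approx1$. A set $E$ that is not a matching leaves a spare
factor $\sqrt h=O(\e^4)$ in \eqref{L}. Now apply the rule
$D_i(vw)=(X_iv)D_iw+(D_iv)w$ to $e^\psi w$. Each $D^\beta e^\psi$ is an
average of $\partial_\iota^\beta e^\psi$ over points $\iota=O(\gamma)$, and
is therefore regular. This proves the first assertion.

The matchings in \eqref{L} contribute the operator $P(-\partial_\iota)$,
where $P(y)=\exp\big(-(\theta-\kappa)\sum_{i<j}\partial_i\partial_j\big)
\prod y_i^2$. The value of $P(-\partial_\iota)e^{\psi+y\cdot\iota}$ at
$\iota=0$ is $\approx\big(e^{-\kappa\sum_{i<j}\partial_i\partial_j}P\big)
(x\one-y)$, which equals $\sigma(x\one-y)$.
\end{proof}

Let $\nabla$ and $\Delta$ be the gradient and Laplacian on the hyperplane
$\sum\xi_i=0$. Put
$$\omega_1=-\frac{d-1}2\,(\eta\delta)^{1/2}\theta^{-1/4},\qquad
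\cH=\frac d2\big(-\delta\theta^{-1/2}\Delta+\eta|\xi|^2\big)+d\omega_1.$$
The harmonic oscillator $\cH$ is non-negative and has a spectral gap. Its
kernel is spanned by
$V_0=\exp\big(-\frac12(\eta/\delta)^{1/2}\theta^{1/4}|\xi|^2\big)$.

Let $\chi$ be a fixed smooth function of $\e^{\varkappa}|\xi|$ that equals
$1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. The small constant
$\varkappa=\varkappa(d)>0$ is chosen in Lemma \ref{flat}.

\begin{lemma}[approximate solution]\label{wkb}
There are functions $\omega_2,\omega_3,\dots$, and polynomials $P_k(\xi)$
with $P_k(0)=0$, all analytic in $(r,\tau)\in[0,1]^2$, such that
$$V=V_0\Big(1+\sum_{k=1}^{2J-2}\e^kP_k\Big)\quad\text{satisfies}\quad
\cL(\chi V)=O(\e^{2J})$$
for bounded $\zeta$ and small $\e$. If $d=2$, the $\omega_j$ do not depend on
$\tau$.
\end{lemma}

\begin{proof}
Moving from $a$ to $a+\iota/\gamma$ changes $\xi$ by $\e$ times a regular
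vector, whose leading term is the projection of $\iota$ on the hyperplane.
It changes $r$, $\tau$ and $\log\e$ by $\e^4$ times regular quantities. So
$\cL V/V_0$ is a polynomial in $\e$ and $\xi$ with regular coefficients.

Put $\zeta=\e\xi$ and expand in powers of $\e$. The coefficients are
polynomials in $\xi$, and the remainders are bounded by polynomials in $\xi$.
Since $\sigma(\omega_0\one)=0$ and $\sum_i\nabla_i=0$, Lemma \ref{local}
shows that the expansion of $\cL$ begins with $\e^2\sigma'\cH$. The function
$\omega_j$ first enters at order $\e^{2j}$, through $x$. Thus for $k\ge1$ the
coefficient of $\e^{k+2}$ in $\cL V$ is
$$\sigma'\big[\cH(P_kV_0)+d\,\omega_{k/2+1}V_0\big]+S_kV_0,$$
where the $\omega$ term is absent for odd $k$, and $S_k$ is a polynomial
determined by earlier choices.

Everything is invariant under $(\e,\xi)\mapsto(-\e,-\xi)$, so by induction
$S_k$ has the parity of $k$. Expanding $S_k$ in Hermite polynomials, we see
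that exactly one choice of $P_k$ and $\omega_{k/2+1}$ makes the coefficient
vanish, and that this $P_k$ has the parity of $k$. The cutoff $\chi$ causes
an error smaller than every power of $\e$.

If $d=2$, then $z_1,z_2$ are linear in $a$, while $h=q$ and $p_{12}=p$. So
$\tau$ enters only through our choice of $m$, $\xi$ and $f$. Repeat the
construction with $\bar m=(a_1+a_2)/2$ as the level, with
$\bar\xi_i=(a_i-\bar m)/(\ell\e^3)$, and with the sum in \eqref{f} replaced
by $q|g'(q\bar m)|(a_1-\bar m)^2$. Lemma \ref{local} holds as before, but
$\tau$ never appears. We obtain functions $\bar\omega_j(r)$ and an
approximate solution $\bar f\bar V$.

If $f$ is formed with the $\bar\omega_j$, then $\log(\bar f/f)$ and
$\bar\xi-\xi$ are power series in $\e$ without constant term, whose
coefficients are polynomials in $\xi$ vanishing at $0$. Re-expanding
$\bar f\bar V/f$ therefore gives a solution of the original equations, and
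uniqueness yields $\omega_j=\bar\omega_j$.
\end{proof}

By \eqref{integrable}, changing $J$ alters $f$ by a bounded factor on the
levels $m\le m_*$.

\section{Upper and Lower Bounds}\label{sec:bounds}

The next lemma controls boxes of every shape, however far from cubic.

\begin{lemma}[barrier]\label{barrier}
For each $M\ge4$ there is a constant $Z$ such that, on the set
$\cR=\{a:m\ge Z,\ z\le z_*-Z\}$,
$$\Gamma\big(\gamma^{2d}\e^{M+2}f\,1_\cR\big)
\le C\big(e^{-c|\xi|^2}+\e^M\big)f.$$
\end{lemma}

\begin{proof}
We may assume $J\ge M$. We choose large constants $H,k,A,Z$ in this order,
and $o(1)$ refers to $Z\to\infty$. Put $W=\chi V+\e^M$ and
$$\Theta(m)=\exp\Big(-dA\int_1^m\gamma\e^{M+2}\Big)
\big(1-e^{z-z_*+Z-1}\big)_+^k,\qquad
\rho=-\frac{\Theta'}{d\gamma\Theta}.$$
Then $\rho\ge A\e^{M+2}$ and $\Theta\le1$, while $\Theta\ge c$ on $\cR$ by
\eqref{integrable}. Since $f\Theta W=\Gamma L(f\Theta W)$ and $\Gamma\ge0$,
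it suffices to prove that
\begin{equation}\label{super}
\cL(\Theta W)\ge c\,\e^{M+2}\Theta
\qquad\text{wherever $m\ge Z$ and $\Theta>0$.}
\end{equation}

Write $\vartheta_i=a_i\partial_i$ and $N=m\gamma=\e^{-4}/\tau$. Applying
$\vartheta_i$ to any of the scales costs a factor $O(1/\tau)=o(N)$. Treating
$|\xi|\le\log\e^{-1}$ and $|\xi|>\log\e^{-1}$ separately, we get
$W\ge\e^M/2$. In the same way, for $\alpha\ne0$,
\begin{equation}\label{slow}
\begin{gathered}
\vartheta^\alpha\log W=o(N^{|\alpha|}),\qquad
\vartheta^\alpha(N\Omega)=o(N^{|\alpha|+1}),\qquad
\vartheta_i\log\Theta=-N\rho,\\
|\vartheta^\alpha(N\rho)|\le CN\rho\,\big(o(N)+N\rho/k\big)^{|\alpha|},
\end{gathered}
\end{equation}
with $C$ independent of $H,k,A$. The last bound holds because
$v=k/(e^{z_*-Z+1-z}-1)$ satisfies $dv/dz=v+v^2/k$.

\smallskip\noindent{\em Case 1: $|\zeta|\le H$ and $\rho\le H$.}
By Lemma \ref{match}, $\sigma(x\one)$ has derivative at least $c$ for
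$x\ge\omega_0-o(1)$. So Lemmas \ref{local} and \ref{wkb} give
$$\cL W\ge\e^{M+2}(c|\xi|^2-C)\ge\e^{M+2}(1-C'W),$$
with $C'$ independent of $A$. By \eqref{slow},
$$D^\alpha(\Theta W)(a+j)-\Theta(a)D^\alpha W(a+j)
=\Theta W\big[(-\rho)^{|\alpha|}1_{\alpha\ne0}+O(\rho/k)+o(\rho)\big],$$
where the constant in $O(\rho/k)$ depends only on $H$ and $d$. Therefore
\begin{align*}
\cL(\Theta W)/\Theta&=\cL W+W\big[\sigma((x+\rho)\one)-\sigma(x\one)
+O(\rho/k)+o(\rho)\big]\\
&\ge\cL W+c\rho W.
\end{align*}
For large $A$ this proves \eqref{super}.

\smallskip\noindent{\em Case 2: $|\zeta|>H$ or $\rho>H$.}
Let $\beta=\log(\max_ia_i/m)$. Let $r_-$ and $\tau_-=r_-^2/z_-$ correspond
to $z_-=\min_iz_i=ze^{-\beta}$, and put
$$N_+=\sqrt{zm}\,\frac{1-r_-}{r_-}\ge N,\qquad\Xi=zmB+N(\omega_0+\rho).$$
Keep only the term of $B$ with the largest $a_j$. Since
$zg''\asymp|g'|/\tau$,
$$zmB\ge cN_+^2\min\{\beta,\tau_-\}^2/\tau_-.$$
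If $\beta\le\tau_-$, then $N_+\asymp N$ and the right side is at least
$cN|\zeta|^2$. Otherwise it equals $cN_+^2\tau_-=c(1-r_-)^2\max_ia_i$, which
is at least $c\e^{-4}N_+$. In both cases
\begin{equation}\label{Xi}
\Xi\ge cHN_+,\qquad\Xi\ge c\gamma\max_ia_i.
\end{equation}

These bounds persist on the part of the cube $a+[0,4]^d$ where $\Theta>0$,
and the right sides may be evaluated either at $a$ or at the running point.
To see this, call $a$ {\dof thin} if $\min_ia_i<m^{2/3}$. If $a$ is not thin,
each $\log a_i$ changes by $o(\tau)$ on the cube. Then all the scales remain
comparable, and $\max\{|\zeta|,\rho\}\ge cH$ throughout. If $a$ is thin, then
throughout the cube $\beta\ge c\log m$ and $z_-\le1$, so that
$\Xi\ge cN_+^2\asymp\max_ia_i$.

Let $\cK$ be the function \eqref{K} for $w=f\Theta W$, and let
$x_i=-\partial_i\log\cK$. By \eqref{gradient} and \eqref{slow}, and because
$g$ decreases, $x_i\ge\Xi/(2a_i)$. From \eqref{derivs},
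$|(z\partial_z)^ng'|\le C(1+z)^n|g'|$, and the right side is decreasing up to
a constant factor. So for $\alpha\ne0$,
$$a_i|\vartheta^\alpha g(z_i)|+|\vartheta^\alpha(zmB)|
\le C\big(\Xi+N_+^2\tau^{1-|\alpha|}\big).$$
Together with \eqref{slow} and \eqref{Xi}, this yields
$$|\partial^\alpha\log\cK|\le\big(C/H+C/k+o(1)\big)x^\alpha
\qquad(2\le|\alpha|\le2d).$$
Consequently $\frac12x^\alpha\cK\le(-\partial)^\alpha\cK\le2x^\alpha\cK$ for
$\alpha\in\{0,1,2\}^d$, wherever $\cK>0$. Elsewhere these derivatives vanish,
as $k>2d$.

Let $\underline x_i$ be the infimum of $x_i$ on the cube. The function
$\cK_\alpha=\prod_i(1-X_i)^{\alpha_i}\cK$ is an average of
$(-\partial)^\alpha\cK$, so it is non-negative. If $\alpha_i\le1$, then
$X_i\cK_\alpha\le e^{-\underline x_i/4}\cK_\alpha$, and hence
$$X_i\cK_\alpha\le\frac4{\underline x_i}(1-X_i)\cK_\alpha,\qquad
(1-X_i)\cK_\alpha\ge c\min\{1,\underline x_i\}\,\cK_\alpha.$$
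By the second inequality and \eqref{Xi}, the term $E=\emptyset$ of \eqref{L}
is at least $c\gamma^{2d}\cK(0)$. By the first, the ratio of any other term
to this one is at most
$$C\prod_{\text{ridges in }E}p_{ij}\prod_{\text{faces adjoining }E}b_i,
\qquad\text{where }b_i=\frac{1-r_i}{r_i\,\underline x_i}
\le\frac{Ca_i}{\sqrt{zm}}\cdot\frac{N_+}{\inf\Xi}.$$

Now $p_{ij}\le zm/(a_ia_j)$, so $p_{ij}b_ib_j\le C/H^2$. Also
$p_{ij}b_j\le C$. Indeed, $a_i\ge\sqrt{zm}$ if $a$ is not thin, and
$\inf\Xi\ge cN_+^2\ge cN_+\sqrt{zm}$ if it is. Add the ridges of $E$ one at a
time. The first brings two new faces and each later one brings at most two,
so the ratio is at most $C/H^2$. For large $H$ we conclude that
$\cL(\Theta W)\ge c\Theta W$, which implies \eqref{super}.
\end{proof}

\begin{lemma}[upper bound]\label{upper}
For each $M\ge4$, if $m$ and $z_*-z$ are large enough, then
$u\le C(e^{-c|\xi|^2}+\e^M)f$.
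\end{lemma}

\begin{proof}
Let $\chi_1$ be a smooth step function of $z$, rising from $0$ at $z_*-Z-1$
to $1$ at $z_*-Z$. Lemma \ref{rec}, applied to $1-\chi_1$, gives
$u=\chi_1-\Gamma L\chi_1$. For $z\ge z_*-Z$ we have $L\chi_1=L1\ge0$. By
Lemma \ref{barrier}, it is enough to show that $|L\chi_1|\le C\gamma^{2d}f$
at the other points. We may assume that $L\chi_1(a)\ne0$. Then
$m\asymp m_*$, and $z=z_*-O(1)$ unless $a$ is thin.

We have $|L\chi_1|\le C\gamma^{2d}e^{Cz\beta}$. For thin $a$ this is trivial,
because $z\beta\ge c\log^2p^{-1}$. Otherwise \eqref{FG} gives
$|L\chi_1|\le C\prod_i(z/a_i+T_i^2)^2$, and
$\gamma\asymp z/m\asymp e^{-2z}$.

The sum in \eqref{f} equals $\sum_i\int_0^{\log(a_i/m)}me^yg(ze^{-y})\,dy$.
The upper limits add up to zero. The integrand is increasing, with derivative
at least $zm|g'(z)|$ for $y\ge0$. Hence
$$\log f\ge\frac{me^{-2z}}z\big(c(z\beta)^2-C\big).$$
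The first factor is at least $1$, and is bounded unless $a$ is thin. So
$f\ge ce^{c(z\beta)^2}$ in both cases, which suffices.
\end{proof}

\begin{lemma}[lower bound]\label{lower}
If $a=m\one$, where $z\ge z_*/2$ and $z_*-z$ is large enough, then
$u(a)\ge c\,(z_*-z)^{-d}f(a)$.
\end{lemma}

\begin{proof}
Let $Z'$ be a large constant, and let $\chi_2$ be a smooth step function of
$z$, falling from $1$ at $z_*-Z'-1$ to $0$ at $z_*-Z'$. Put
$w=f\chi V\chi_2$ and $\mathcal W=\{|z-z_*+Z'|\le2,\ |\zeta|\le1\}$. Lemmas
\ref{local} and \ref{wkb} give
$|Lw|\le C\gamma^{2d}f\,(\e^7+1_{\mathcal W})$.

Insert this into $f(a)=w(a)=\Gamma Lw(a)$. By Lemma \ref{barrier} with $M=4$,
the term $\e^7$ contributes at most $f(a)/2$ if $Z'$ is large. On
$\mathcal W$ we have $f\le C$ and $\gamma\le C/\ell$, and $\mathcal W$
contains $O(\ell^d)$ lattice points. So \eqref{green} gives
$$f(a)\le C(z_*-z)^d\,u(a)/\min_{\mathcal W}u.$$

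It remains to see that $u\ge c$ on $\mathcal W$. The cube $\{1,\dots,n\}^d$
grows to the next one if, for each $i$, the two layers beyond its upper face
in direction $i$ contain an occupied site. By the Harris inequality,
$u(k\one)\ge\prod_{n\ge k}(1-e^{-2qn^{d-1}})^d$. This is bounded below when
$qk^{d-1}\ge z_*-C$, and $u$ is increasing.
\end{proof}

\section{Large Boxes}\label{sec:poly}

We use two classical facts \cite{dl}. The first is {\dof Markov's
inequality}: a polynomial $P$ of degree $n$ on an interval of length $l$
satisfies $\max|P'|\le2n^2l^{-1}\max|P|$. Applying it along segments gives
the same bound for partial derivatives on a cube or a standard simplex of
side $l$, with $C$ in place of $2$. So $|P|$ exceeds half its maximum over a
cube on some subcube of side $cl/n^2$. Hence, for a grid of mesh at most
$c'l/n^2$,
\begin{equation}\label{grid}
\max|P|\le Cn^{2d}\times
\big(\text{mean of $|P|$ over the grid points in the cube}\big).
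\end{equation}
The second is {\dof Bernstein's theorem}: if a function is analytic and
bounded by $1$ within distance $\rho\le1$ of $[-1,1]$, then its $n$th
Chebyshev coefficient is $O(e^{-c\rho n})$. We apply this in each variable in
turn.

Near the level $m_*$ we use the variables
$$s=e^{-z_*},\qquad\tau_*=1/z_*,\qquad y_i=s^2(a_i-m_*).$$
Then $a_i=m_*(1+\tau_*y_i)$, and
\begin{equation}\label{outer}
z_i-z_*=\frac1{\tau_*}\Big(\prod_{j\ne i}(1+\tau_*y_j)-1\Big),\qquad
\frac{zm}{a_ia_j}=s^2\prod_{k\ne i,j}(1+\tau_*y_k).
\end{equation}
These are polynomials in $(y,s,\tau_*)$, and do not involve $\tau_*$ if
$d=2$. Given a large number $\Sigma$, call a polynomial in $(y,s,\tau_*)$
{\dof moderate} if it does not depend on $p$, has degree at most $\Sigma^C$,
and has coefficients bounded by $\exp(\Sigma^C)$.

\begin{lemma}[polynomial approximation]\label{poly}
There is a constant $C_0=C_0(d)$ with the following property. For each large
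$\Sigma$ there are moderate polynomials $\Pi,\Pi_1,\Pi_2$ such that, if
$s\le\Sigma^{-C_0}$ and $y\in[-\log\Sigma,0]^d$, then:
\begin{mylist}
\item $|u-\Pi|\le e^{-\Sigma}f$ and $|L\Pi|\le e^{-\Sigma}\gamma^{2d}f$ at
lattice points;
\item $\Pi/f-\Pi_1$ and $V-\Pi_2$ are bounded by $e^{-\Sigma}$, as are their
$y$-derivatives up to order $2d$.
\end{mylist}
If $d=2$, the bound on $\Pi/f-\Pi_1$ remains true on the diagonal when
$\tau_*$ is replaced by $0$ in $\Pi_1$.
\end{lemma}

\begin{proof}
We work in the orthant $y_i\ge-\log\Sigma$. Put
$$\langle y\rangle=\sum_i(y_i+\log\Sigma),\qquad
Y=\lceil\Sigma^{5d^2}\rceil,\qquad\cT=\{\langle y\rangle\le Y\},$$
and $e_i=T_i/s$. Since $\tau_*\log\Sigma\le1/C_0$, \eqref{outer} gives
$$z_i-z_*\ge-(d-1)\log\Sigma+\frac12\sum_{j\ne i}(y_j+\log\Sigma).$$
Therefore $e_i\le\Sigma^{d-1}$, and
$s^{-4d}L1\le\prod_ie_i^4\le\Sigma^{4d^2}e^{-2\langle y\rangle}$. Also
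$$\frac{G_i}{s^2}=se_iX_i\frac{1-X_i}{s^2}+e_i^2X_i^2,\qquad
\frac{F_i}{s^2}=\frac{1-X_i}{s^2}+\frac{G_i}{s^2},$$
and $X_i$ shifts $y_i$ by $s^2$.

The functions $e_i$, $1-p_{ij}$ and $s^{-4d}L1$ are exponentials of
polynomials that are $O(Y^d)$ on $\cT$. Truncate each exponential series at
order $Y^{d+2}$, with error at most $e^{-Y^3}$. This turns $s^{-4d}L$ into an
operator $L'$ on polynomials, and $s^{-4d}L1$ into a polynomial $b$. Define
$$\|w\|=\sup_\cT|w|\,e^{-Y(Y-\langle y\rangle)},\qquad
I_iw(y)=\int_0^{Y-\langle y\rangle}w(y_1,\dots,y_i+t,\dots,y_d)\,dt.$$
The operators $I_i$ preserve polynomials, commute with each other, have norm
at most $1/Y$, and satisfy $-\partial_iI_iw=w$. Put
$$I=\prod_iI_i^2,\qquad\mathcal E=1-L'I,\qquad
w=I\sum_{k<Y^3}\mathcal E^kb,\qquad\Pi=1-w.$$
All the polynomials arising here are moderate, with exponents that do not
depend on $C_0$.

Markov's inequality on simplices of side $1/Y$ gives
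$\|\partial_iP\|\le\Sigma^C\|P\|$ for polynomials of such degrees. On them
$X_i=\exp(s^2\partial_i)$. So, up to an operator of norm
$s\Sigma^C+e^{-Y}$, the operator $L'$ is $\prod_i(-\partial_i+e_i^2)^2$ with
the coefficients on the left. For large $C_0$ it follows that
$$\|\mathcal EP\|\le\big(C\Sigma^{4d^2}/Y+s\Sigma^C+e^{-Y}\big)\|P\|
\le\tfrac12\|P\|.$$
Since $L'w=b-\mathcal E^{Y^3}b$, we obtain
$$|L\Pi|\le s^{4d}e^{-Y^2}\ \text{ on }\cT,\qquad
\|w\|\le\Sigma^Ce^{-2Y}.$$

Let $\chi_3$ be a smooth step function of $\langle y\rangle$, falling from
$1$ at $Y-2/Y$ to $0$ at $Y-1/Y$. Near this strip, $w$ and its derivatives
are at most $\Sigma^Ce^{-2Y}$. So
$|L1-L(\chi_3w)|\le s^{4d}e^{-\max\{Y,\langle y\rangle\}}$ on the whole
orthant. By Lemma \ref{rec},
$$1-u-\chi_3w=\Gamma\big(L1-L(\chi_3w)\big).$$
By \eqref{green}, $\Gamma$ is at most $s^{-2d}(1+\langle y\rangle)^d$ when
its second argument has coordinates $y$. The lattice has density $s^{-2d}$,
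so the powers of $s$ cancel. Thus $|u-\Pi|\le CY^{2d}e^{-Y}$ on
$[-\log\Sigma,0]^d$. There $|\log f|\le C\Sigma^{2d}$ and $\gamma\ge cs^2$,
and (i) follows.

For (ii), regard $y,s,\tau_*$ as independent variables in
$$[-\log\Sigma,0]^d\times[0,\Sigma^{-2d}]\times[0,(10d\log\Sigma)^{-1}].$$
Write $m=m_*(1+\tau_*\bar y)$, so that $\bar y$ is analytic in $(y,\tau_*)$.
Then $z-z_*$, $z/z_*$ and $h/s^2$ are polynomials in $(\bar y,\tau_*)$, and
$e^{-z}=se^{z_*-z}$. Hence $r$, $\tau$, $\e^{\pm1}$, $\xi$, $\gamma/s^2$ and
$g/s^2$ are analytic within distance $\Sigma^{-2d}$ of this set. So are $1/f$
and $V$, which are bounded there by $\exp(\Sigma^C)$.

By Bernstein's theorem, $1/f$ and $V$ are within $e^{-Y^3}$ of moderate
polynomials, together with their derivatives. Multiplying the first of these
by $\Pi$ gives $\Pi_1$. If $d=2$, then $\Pi$ does not involve $\tau_*$, and
by Lemma \ref{wkb} neither does $f$ on the diagonal.
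\end{proof}

The degrees do not depend on $C_0$. We take $C_0$ so large that the lattice,
of mesh $s^2$, is fine enough for every use of \eqref{grid} below.

\section{Convergence of the Ratio}\label{sec:ratio}

Fix a level $m'$ at which $\e$ is small and $1-r\le\e^4$. In the next lemma,
all scales, as well as $\sigma$, $D_i$, $\cH$ and $V_0$, are frozen at $m'$.
From now on $R$ denotes the number $\e^{-\varkappa}$. We use the linear
coordinates
$$a=(m'+\ell\e^2t)\one+\ell\e^3\xi,\qquad\textstyle\sum_i\xi_i=0.$$
For $|t|,|\xi|=O(R)$, this $\xi$ differs from the earlier one by
$O(\e^2R^2)$. We weight each lattice point by the volume of a lattice cell in
these coordinates. We write $\langle\cdot,\cdot\rangle$ for the resulting
inner product, and $\|\cdot\|_T$ for the $L^2$ norm on $\{|t|\le T\}$.

\begin{lemma}[contraction]\label{flat}
Let $\varkappa$ be small enough. If $k$ is supported in $\{|\xi|\le2R\}$ and
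$R\le T=O(R)$, then there is a number $K'$ with $|K'|\le C\|k\|_{4T}$ and
$$\|k-K'V_0\|_T\le CR^{-1}\|k\|_{4T}+C\e^{-3}\|\cL k\|_{4T}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{local}, for $|t|,|\xi|=O(R)$,
\begin{equation}\label{frozen}
\cL=\sigma(\omega_0\one-D)
+d\sigma'\e^2\big(\omega_1+\tfrac12\eta|\xi|^2\big)
+\sum_{\alpha,j}A'_{\alpha j}X^jD^\alpha,
\end{equation}
where $A'_{\alpha j}=O(\e^2R^2)$ and $A'_{0j}=O(\e^3R)$. Moreover,
$D^\beta A'_{\alpha j}=O(\e^3R)$ for $\beta\ne0$. Indeed, $D_i\zeta=O(\e^2)$,
the other variables change at rate $O(\e^4)$, and the $\zeta$-derivatives of
the coefficients are $O(|\zeta|+\e^2)$.

We first show that $k$ is close to a smoothed version of itself. Let
$\phi(t)$ be a smooth function of $t/T$, equal to $1$ for $|t|\le2T$ and to
$0$ for $|t|\ge3T$. Moving differences to the left in \eqref{frozen}, we get
$$\sigma(\omega_0\one-D)(\phi k)=\phi\,\cL k
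+\sum_{\alpha\in\{0,1,2\}^d}D^\alpha k_\alpha,\qquad
\|k_\alpha\|\le C\e^2R^2\|k\|_{4T}.$$
At frequency $n\in[-\pi,\pi]^d$, the operator $-D_i$ multiplies by
$y_i=(1-e^{\mathrm in_i})/\gamma$, whose real part is non-negative. Put
$\Upsilon=\min\{1,|\sum y_i|+|y|^2\}$. Lemma \ref{match} and Parseval's
identity give
$$\|\Upsilon\,\widehat{\phi k}\|\le C\e^2R^2\|k\|_{4T}+C\|\cL k\|_{4T}.$$

Let $\varphi\ge0$ be a smooth bump of radius $R^{-3}$ in $(t,\xi)$, with
$\langle\varphi,1\rangle=1$. Its Fourier transform satisfies
$$|1-\hat\varphi|\le\min\Big\{2,\ \frac1{R^3}
\Big(\frac{|\sum n_i|}{\gamma\e^2}+\frac{|n|}{\gamma\e}\Big)\Big\}
\le CR^{-3}(1+\e^{-2}\Upsilon).$$
Therefore
\begin{equation}\label{smooth}
\|k-\varphi*k\|_T\le CR^{-1}\|k\|_{4T}+C\e^{-2}\|\cL k\|_{4T}.
\end{equation}

We next identify $\varphi*k$. On smooth functions,
$D_i=\e\nabla_i+\e^2\partial_t/d+O(\gamma)$. Let $\psi$ be supported in
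$\{|t|\le3T\}$, with derivatives up to order $2d+3$ bounded by $R^C$. By
\eqref{frozen}, the adjoint of $\cL$ sends $\psi$ to
$\e^2\sigma'(\partial_t+\cH)\psi+O(\e^3R^C)$ on the support of $k$. Hence
\begin{equation}\label{weak}
|\langle k,(\partial_t+\cH)\psi\rangle|
\le CR^C\big(\e\|k\|_{4T}+\e^{-2}\|\cL k\|_{4T}\big).
\end{equation}

Let $\varphi_0$ be the translate of $\varphi$ to a lattice point
$(t_0,\xi_0)$ with $|t_0|\le T$ and $|\xi_0|\le3R$. Let $\varphi_*$ be $V_0$
times a fixed bump in $|t|\le1$, normalized so that $\iint\varphi_*V_0=1$.
Put $v_0=\iint\varphi_0V_0$ and
$$\psi(t)=\int_{-\infty}^te^{-(t-t')\cH}(\varphi_0-v_0\varphi_*)(t')\,dt'.$$
The norms $\|(1+\cH)^l\cdot\|_{L^2}$ are contracted by the semigroup, and
control any given number of derivatives when $l$ is large. So the derivatives
of $\psi$ are bounded by $R^C$. Also $\psi$ vanishes for $t<-T-1$. For
$t>T+1$ it is orthogonal to $V_0$, and so decays exponentially.

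We may therefore apply \eqref{weak} to $\phi\psi$, the cutoff costing only
$O(e^{-cR})\|k\|_{4T}$. With $K'=\langle k,\varphi_*\rangle$, it shows that
$|\langle k,\varphi_0\rangle-K'v_0|$ is bounded by the right side of
\eqref{weak}. Finally $v_0=V_0(\xi_0)+O(R^{-3}e^{-c|\xi_0|^2})$. Take the
norm over $(t_0,\xi_0)$ and add \eqref{smooth}. The exponents of $R$ depend
only on $d$, so the lemma follows for small $\varkappa$.
\end{proof}

Call a quantity {\dof negligible} if it is $O(\e^n)$, where $n\to\infty$ as
$J\to\infty$.

\begin{lemma}[ratio]\label{ratio}
There is a number $K=K(p,J)\in[c,C]$ such that $u/f-KV$ is negligible,
uniformly over all lattice points with $m$ and $z_*-z$ large.
\end{lemma}

\begin{proof}
Let $K$ be the value of $u/f$ at $\lceil q^{-1/(d-1)}\rceil\one$. By Lemma
\ref{upper} with $M=J$, we have $K\le C$, and $u/f$ is negligible for
$|\xi|\ge\e^{-\varkappa}/4$. So is $V$.

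Put $\Sigma_1=s^{-1/(3C_0)}$. For large $\Sigma\le\Sigma_1$, let
$m_\Sigma=m_*-s^{-2}\log\Sigma$. At this level,
$\Sigma^{-C}\le\e\le\Sigma^{-c}$ and $1-r\le\e^4$. We choose a function $U$
and a range of levels as follows.
\begin{mylist}
\item If $\Sigma\ge\Sigma_1^{1/2}$, let $U=u$, and take the levels from a
large constant up to $m_\Sigma+s^{-2}$.
\item If $\Sigma<\Sigma_1^{1/2}$, let $U$ be the polynomial $\Pi$ of Lemma
\ref{poly} for the parameter $\Sigma^3$, and take the levels from
$m_{\Sigma^2}-1$ to $m_\Sigma+s^{-2}$.
\end{mylist}
In both cases, $(U-u)/f$ and $\cL(U/f)$ are negligible in the range, for
$|\zeta|\le1$.

We also have the following principle. Suppose that $|K'|\le\Sigma^C$, and
that $U/f-K'V$ has negligible mean modulus on a lattice cube of side
$10/\gamma$ in this region. Then its differences $D^\alpha$ of order at most
$2d$ are negligible at every point of the cube. In case (i) this is trivial,
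since $\gamma\ge c\e^C$ in the range. In case (ii) it follows from Lemma
\ref{poly}(ii), \eqref{grid} and Markov's inequality.

Apply the principle with $K'=0$ where $\chi$ is not constant. By Lemma
\ref{local}, $k_0=\chi U/f$ has negligible $\cL k_0$ throughout the range. By
Lemma \ref{wkb}, the same holds for $\chi V$.

Now take $m'=m_\Sigma$. For $T=O(R)$ we have $\|k_0\|_T\le CR$ and
$\|\chi V-V_0\|_T\le R^{-1}$. Apply Lemma \ref{flat} successively with
$T=4^lR,\dots,4R,R$, each time subtracting the resulting multiple of
$\chi V$. Each step multiplies the norm by at most $C/R$ and adds a
negligible term. As $l$ is arbitrary, there is a number $K_\Sigma=O(R)$ such
that $k=\chi(U/f-K_\Sigma V)$ has negligible norm $\|k\|_R$. By the
principle, $k$ and its differences are negligible at every point with
$|t|\le3$.

Let $\chi_4$ be a smooth step function of $t$, falling from $1$ at $t=1$ to
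$0$ at $t=2$. Then $\cL(\chi_4k)$ is negligible throughout the range. Insert
this into $f\chi_4k=\Gamma L(f\chi_4k)$, and use Lemma \ref{barrier} with
$M=4$. At all levels $m\le m_\Sigma$ of the range we obtain
\begin{equation}\label{step}
|u/f-K_\Sigma V|\le C(\e+\Sigma^{-1})^n,
\end{equation}
where $n\to\infty$ as $J\to\infty$.

Evaluate \eqref{step} on the diagonal, where $V=1$. This gives
$|K_\Sigma-K|\le C\Sigma^{-cn}$ in case (i), and
$|K_\Sigma-K_{\Sigma^2}|\le C\Sigma^{-cn}$ in case (ii). By repeated
squaring, the first bound holds for all $\Sigma$. For a point of level
$m\ge m_{\Sigma_1}$, now use \eqref{step} with $m_\Sigma=m$. For lower levels
use $\Sigma=\Sigma_1$, noting that $\Sigma_1^{-1}\le p^c\le C\e^c$. This
proves that $u/f-KV$ is negligible.

Finally, take a diagonal point at which $z_*-z$ is close to a large constant.
There $\e\le Ce^{-(z_*-z)/4}$, so Lemma \ref{lower} gives $K\ge c$ for large
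$J$. Changing $J$ alters $K$ by a bounded factor.
\end{proof}

\section{The Expansion}\label{sec:end}

\begin{lemma}[extrapolation]\label{extra}
Let $k$ be a bounded function on an interval $(0,x_0)$, and let $C_1\ge1$ and
$n\in\mathbb N$. Suppose that for every large $\Sigma$, some polynomial of
degree at most $\Sigma^{C_1}$ is within $O(\Sigma^{-n})$ of $k$ on
$(0,\Sigma^{-C_1}]$. Then, for each non-integer $n'\le n/(4C_1)$, the
function $k(x)$ equals a polynomial plus $O(x^{n'})$ as $x\to0$.
\end{lemma}

\begin{proof}
The polynomial is bounded on $[0,\Sigma^{-C_1}]$, so by Markov's inequality
its $n$th derivative is $O(\Sigma^{3C_1n})$ there. Put $x=\Sigma^{-4C_1}$,
and let $P_x$ be its Taylor polynomial of degree $n-1$ at $0$. Then
$|k-P_x|=O(\Sigma^{-n})=O(x^{n'})$ on $(0,x]$.

Hence the coefficients of degree $i$ in $P_x$ and $P_{x/2}$ differ by
$O(x^{n'-i})$. Sum over dyadic $x$. For $i<n'$ the coefficients converge,
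with error $O(x^{n'-i})$. For $i>n'$ they are $O(x^{n'-i})$. The limits form
the required polynomial.
\end{proof}

Say that a function of $p$ {\dof expands in} a variable $x=x(p)$ if it equals
a polynomial in $x$ plus $O(x^n)$, where $n\to\infty$ as $J\to\infty$. Define
$K_1$ by
\begin{equation}\label{product}
u(\one)=K\,K_1\,f(\one).
\end{equation}

\begin{lemma}[large boxes]\label{large}
$\log K$ expands in $\sqrt q$ if $d=2$, and in $1/z_*$ if $d\ge3$.
\end{lemma}

\begin{proof}
Let $s\le\Sigma^{-C_0}$. By Lemmas \ref{poly} and \ref{ratio}, $\Pi_1-K$ is
negligible at the diagonal lattice points with
$y_1\in[-\log\Sigma,1-\log\Sigma]$, where $\e\le\Sigma^{-c}$. By \eqref{grid}
in one variable,
$$K=\Pi_1(-\one\log\Sigma,s,\tau_*)+O(\Sigma^{-n}),$$
with $n\to\infty$ as $J\to\infty$.

If $d=2$, we may set $\tau_*=0$, and $s=\sqrt q$. If $d\ge3$ and
$\tau_*\le\Sigma^{-C}$, we may set $s=0$, because $s=e^{-1/\tau_*}$ and
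$\Pi_1$ is moderate. In either case Lemma \ref{extra} applies. Since
$K\ge c$, we may take logarithms.
\end{proof}

\begin{lemma}[small boxes]\label{small}
$\log K_1$ expands in $\sqrt q$.
\end{lemma}

\begin{proof}
Let $\sqrt q\le\Sigma^{-2d}$ and $\mathcal B=\{a:m<\Sigma\}$. Applying Lemma
\ref{rec} to $u1_{\mathcal B}$, we get
\begin{equation}\label{flux}
K_1=-\sum_{a\in\mathcal B,\ a+j\notin\mathcal B}
\frac{\Gamma(\one,a)L_j(a)f(a+j)}{f(\one)}\cdot\frac{u(a+j)}{Kf(a+j)}.
\end{equation}
The sum has at most $\Sigma^C$ terms.

The coefficients of \eqref{L} in the form \eqref{FG2} are bounded, since
$p_{ij}\le z_i$ and $(1-r_i)/r_i\le Cz_i^{-1/2}$. With \eqref{gradient} and
$B\ge0$, this gives $|L_j(a)|f(a+j)\le Cf(a)$ on $\mathcal B$. Lemmas
\ref{barrier} and \ref{upper} show that
$$\Gamma(b,a)f(a)\le C\Sigma^Cf(b)\quad\text{and}\quad u(b)\le Cf(b)$$
for $a,b\in\mathcal B$, once the level of $b$ exceeds a constant. A bounded
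number of applications of the recursions for $\Gamma$ and $u$ extends both
bounds to $b=\one$. So $K_1\le C$, and the first fraction in \eqref{flux} is
$O(\Sigma^C)$. By Lemma \ref{ratio}, we may replace the second fraction by
$V(a+j)$. The total error is $O(\Sigma^{-n})$, where $n\to\infty$ as
$J\to\infty$.

Since $g(z)+\frac12\log z$ is analytic in $\sqrt z$, we have
$$f(b)/f(\one)=q^{-\sum_i(b_i-1)/2}\times
\big(\text{a non-vanishing analytic function of }\sqrt q\big).$$
Each absorbed site increases the sum of the side lengths by at most $2$. So
the polynomial $\Gamma(\one,a)L_j(a)$ vanishes at $p=0$ to order at least
$\frac12\sum_i(a_i+j_i-1)$. The modified sum \eqref{flux} is therefore an
analytic function of $\sqrt q$ on the disc of radius $\Sigma^{-d}$, bounded
there by $\exp(\Sigma^C)$. A Taylor polynomial of degree $\Sigma^{C'}$
approximates it within $e^{-\Sigma}$ on $[0,\Sigma^{-2d}]$. By Lemma
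\ref{extra}, $K_1$ expands in $\sqrt q$.

Finally, fix a large odd $k$. A cube of side $k$ can be grown from one site
by absorbing $d(k-1)/2$ prescribed sites. So Lemma \ref{ratio} gives
$$u(\one)\ge p^{d(k-1)/2}u(k\one)\ge c\,p^{d(k-1)/2}f(k\one)\ge cf(\one).$$
Thus $K_1\ge c$, and we may take logarithms.
\end{proof}

Only the explicit factor in \eqref{product} remains.

\begin{proof}[Proof of Theorems \ref{main} and \ref{full}]
By \eqref{f},
$$\log f(\one)=-d\int_1^{m_*}g(z)\,dm
+d\sum_{j=0}^J\int_1^{m_*}\gamma\e^{2j}\omega_j\,dm.$$
Here $h=q^{1/(d-1)}z^{(d-2)/(d-1)}$, and
\begin{equation}\label{change}
\gamma\e^{2j}\,dm=\frac{\e^{2j-4}\,dz}{(d-1)r^2}
=\frac{h^{(j-2)/4}}{d-1}\,\big(r(1-r)\big)^{-j/2}\,\frac{2-r}Q\,dr.
\end{equation}
Extend the $g$ term and the terms $j=0,1$ to $m\in(0,\infty)$. By
\eqref{change} and \eqref{lambdas}, they then add up to $\Lambda(q)$. The
correction from $(0,1)$ is $-\frac d2\log q$ plus a convergent series in
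$\sqrt q$.

Suppose that $d=2$. Then $h=q=e^{-2z_*}$, and the correction from
$(m_*,\infty)$ is also a convergent series in $\sqrt q$. For $j\ge2$, the
function $\omega_j$ depends only on $r$. At the lower limit $r/\sqrt q$, and
at the upper limit $(1-r)/\sqrt q$, are non-vanishing analytic functions of
$\sqrt q$. Integrating \eqref{change} termwise near $r=0$ and $r=1$, we find
that the $j$th term is
$$q^{(j-2)/4}(A_j+B_j\log q)+\big(\text{a convergent series in }\sqrt q\big),$$
with constants $A_j,B_j$. A logarithm arises only when $j$ is even. Combine
this with \eqref{product} and Lemmas \ref{large} and \ref{small}, and
substitute $q=p+p^2/2+\cdots$. Since $J$ is arbitrary and the coefficients of
an asymptotic expansion are unique, Theorem \ref{full}(i) follows.

Suppose now that $d\ge3$. Errors $O(p^c)$ are smaller than every power of
$1/z_*$, so we ignore them; in particular we may replace $\Lambda(q)$ by
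$\Lambda(p)$. For $z\le1$, the integrand $\gamma\e^{2j}\omega_j$ is
$m^{-1/2-j/4}$ times an analytic function of $\sqrt z$. So this range
contributes a constant for $j\ge3$, and a constant plus
$\frac d{d-1}\omega_2(0,1)\log q^{-1}$ for $j=2$.

For $z\ge1$ we have $h=e^{-2z_*}(z/z_*)^{(d-2)/(d-1)}$. Up to factors
$1+O(e^{-z})$,
$$r=1,\qquad\tau=1/z,\qquad g=e^{-2z},\qquad
\e^8=(z/z_*)^{(d-2)/(d-1)}e^{2(z-z_*)}.$$
In the terms $j\ge3$, and in the corrections from $(m_*,\infty)$, the
integrand decays exponentially in $|z-z_*|$. Taylor expansion in $1/z_*$ at
fixed $z-z_*$ gives each of them a complete expansion in powers of $1/z_*$.
The term $j=2$ contributes a constant plus
\begin{multline*}
\frac d{d-1}\int_1^{z_*}\omega_2(1,1/z)\,dz\\
=\frac d{d-1}\big[\omega_2(1,0)\,z_*+\partial_\tau\omega_2(1,0)\log z_*\big]
+\big(\text{a series in }1/z_*\big).
\end{multline*}
Recall that $(2d-2)z_*=\log q^{-1}-(d-2)\log z_*$, and that the growth
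probability is $p\,u(\one)$. With Lemmas \ref{large} and \ref{small}, we
obtain Theorem \ref{full}(ii), where
\begin{equation}\label{nu}
\begin{aligned}
\nu&=1-\frac d2-\frac d{d-1}\,\omega_2(0,1)
-\frac d{2(d-1)^2}\,\omega_2(1,0),\\
\nu'&=\frac d{d-1}\Big[\partial_\tau\omega_2(1,0)
-\frac{d-2}{2d-2}\,\omega_2(1,0)\Big].
\end{aligned}
\end{equation}
The same formulas hold for $d=2$, where they give $\nu=c_0'$ and $\nu'=0$.
Theorem \ref{main} is the case $n=0$ of Theorem \ref{full}.
\end{proof}

\section*{Open Problems}

\begin{mylist}
\item Is there a formula for the constant $c$ in Theorem \ref{main}? Is
$\nu'\ne0$ for every $d\ge3$?
\item Do the series in Theorem \ref{full} diverge?
\item Find a complete expansion for the modified local model of
\cite{gh-local}. Diagonal steps dominate for small rectangles in that model,
so Lemma \ref{local} would need a new form.
\item What happens if the distance in (L1) exceeds $2$, as asked in
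\cite{gh-local}? The active set then need not be a box.
\end{mylist}

\end{document}
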